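\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Cas}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\past}{past}

\begin{document}

\title{Sharp comparison inequalities for random rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
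\maketitle

\begin{abstract}
We prove analogues for Haar orthogonal matrices of the Gaussian comparison
theorems of Chevet, Sudakov--Fernique and Gordon. They have sharp constants and
apply to arbitrary subsets of the sphere. The basic inequality is exact in every
dimension. It implies that the kinematic bound for randomly rotated convex cones
remains true without convexity. It also implies that the three transform bounds
of Marcus, Spielman and Srivastava hold for the random matrices themselves, and
not just for their expected characteristic polynomials. The additive bounds
extend to quadratic and bilinear forms restricted to arbitrary sets. The proof is a
maximum principle for the Casimir operator of the conformal group $SO(N,2)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Marcus, Spielman and Srivastava \cite{MSS} showed that the transforms of free
probability bound the largest root of the expected characteristic polynomial of
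$A+U^TBU$ in every dimension, where $U$ is a random rotation. Their argument is
about polynomials. It does not explain why a matrix of fixed size should respect
a bound that comes from infinite dimensions, and it says little about a typical $U$.

For Gaussian matrices there is such an explanation. The free bounds on their norms
are special cases of comparison theorems that hold for arbitrary index sets.
We prove comparison theorems of the same strength for random rotations,
and we derive the three bounds of \cite{MSS} for typical rotations from them.
We first state these theorems, which involve neither polynomials nor eigenvalues.

\subsection{Comparison Inequalities}

Let $N\ge2$, and let $d$ be the geodesic distance on the unit sphere
$\S\subset\R^N$. The letters $U$ and $V$ denote Haar distributed elements of
$O(N)$, and $g$ and $h$ denote uniformly random points of $\S$. All of these,
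with or without subscripts, are independent.

\subsubsection*{Sums of Functions}

\begin{theorem}\label{thm:sums}
If $f_1,f_2:\S\to\R$ are $1$-Lipschitz and $\lambda>0$, then
\begin{equation}\label{eq:sums}
 \E\, e^{\lambda\max_{v}\left(f_1(v)+f_2(Uv)\right)}\cdot \E\, e^{-\lambda d(g,h)}
 \;\le\; \E\, e^{\lambda f_1(g)}\cdot \E\, e^{\lambda f_2(h)} .
\end{equation}
Equality holds whenever one of the two functions is $-d(\cdot,p)$ for a point $p$.
\end{theorem}

Define the \emph{angular width} of a nonempty set $S\subseteq\S$ by
$\omega(S)=\pi/2-\E\,d(g,S)$. Taking $f_1=-d(\cdot,S)$ and $f_2=-d(\cdot,T)$ and
letting $\lambda\to0$ gives a form of Chevet's inequality.

\begin{corollary}\label{cor:chevet}
For all nonempty $S,T\subseteq\S$,
\[
 \E\Big[\frac{\pi}{2}-d(US,T)\Big]\le\omega(S)+\omega(T).
\]
\end{corollary}

This is an equality if $S$ is a point. It is also asymptotically an equality for
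the unit spheres of subspaces of dimensions $aN$ and $bN$ with $a+b<1$. In that
case the right side tends to $\arcsin\sqrt a+\arcsin\sqrt b$, which is the edge
of the limiting law of the principal angles.

\subsubsection*{Arbitrary Families of Pairs}

The next result plays the role of the Sudakov--Fernique inequality. The index set
need not be a product.

\begin{theorem}\label{thm:pairs}
Let $\cP\subseteq\S\times\S$ be compact and nonempty, let $t:\cP\to\R$ be
continuous, and let $\lambda>0$. Then
\[
 \E\, e^{\lambda\max_{\cP}\left(t(v,x)-d(Uv,x)\right)}\cdot \E\, e^{-\lambda d(g,h)}
 \;\le\;(1+\pi\lambda)\;
 \E\, e^{\lambda\max_{\cP}\left(t(v,x)-d(g,v)-d(h,x)\right)} .
\]
\end{theorem}

\subsubsection*{Intersections}

Theorem~\ref{thm:pairs} lets us replace each constraint $Uv=x$ in a random
feasibility problem by one inequality involving two random vectors. Write
$a_+=\max(a,0)$ and
\[
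 \eta(\eps)=N\exp\big(-(N-1)\eps^2/16\big).
\]

\begin{theorem}\label{thm:escape}
Let $\cP$ be a compact set of tuples $(v_1,x_1,\dots,v_k,x_k)\in\S^{2k}$, and let
$0<\eps<1$. Then
\begin{multline*}
 \P\big(\text{some tuple in }\cP\text{ has }U_jv_j=x_j\text{ for all }j\big)\\
 \le\P\big(\text{some tuple in }\cP\text{ has }
 \ip{g_j}{v_j}_+^2+\ip{h_j}{x_j}_+^2\ge1-\eps\text{ for all }j\big)+k\,\eta(\eps).
\end{multline*}
\end{theorem}

For a nonempty compact $S\subseteq\S$, set
\[
 \delta(S)=\E\max_{v\in S}\ip{g}{v}_+^2 .
\]
Then $N\delta(S)$ is the statistical dimension of the cone over $S$, in the sense
of \cite{ALMT}. For the unit sphere of a subspace it is the usual dimension.
The following corollary says that sets whose codimensions add up to more than the
ambient dimension do not meet in general position.

\begin{corollary}\label{cor:kinematic}
If $S_1,\dots,S_k\subseteq\S$ are nonempty and compact, $0<\eps<1$, and
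$\sum_{j}(1-\delta(S_j))>1+3k\eps$, then
\[
 \P\big(U_1S_1\cap\dots\cap U_kS_k\neq\varnothing\big)\le3k^2\eta(\eps).
\]
\end{corollary}

\subsection{Motivation and Related Results}

\subsubsection*{Finite Free Probability}
The bounds of \cite{MSS} are a main ingredient in the construction of bipartite Ramanujan
graphs of all sizes \cite{IF4}. Leake and Ryder \cite{LR} showed that the
symmetric additive bound is a special case of the submodular inequality
\[
 \lambda_1(p\boxplus q\boxplus r)+\lambda_1(r)\le
 \lambda_1(p\boxplus r)+\lambda_1(q\boxplus r)
\]
for largest roots. The logarithm of \eqref{eq:sums} has the same shape, with a
single point in the role of $r$. Other recent work relates the finite free
convolutions to $\beta$-ensembles \cite{GM} and to information inequalities
\cite{GSS}. We do not use any of these results in our proofs.

\subsubsection*{Gaussian Comparison}
Our models are the inequalities of Slepian \cite{Sl}, Chevet \cite{Ch} and Gordon
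\cite{Go85}, and Gordon's theorem on escape through a mesh \cite{Go88}. Chevet's
inequality is the limit of Corollary~\ref{cor:chevet} in which $S$ and $T$ lie in
a fixed subspace and $N\to\infty$. For Haar matrices, the classical method is to
compare $U$ with a Gaussian matrix by convexity \cite{DMT,Tr}, and this loses a
constant factor. Sharp results were obtained for some convex problems by reducing
them to Gordon's theorem \cite{TH}. To our knowledge, no sharp comparison theorem
for a Haar matrix and two arbitrary sets was known, even asymptotically.

\subsubsection*{Conic Integral Geometry}
For convex cones, Corollary~\ref{cor:kinematic} is, up to the form of the error term, one half of the approximate
kinematic formula of Amelunxen, Lotz, McCoy and Tropp \cite{ALMT}; see \cite{MT}
for more than two cones. The other half of that formula shows that our threshold
cannot be improved. Their proof uses conic intrinsic volumes and depends on
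convexity. When $k=2$ and one of the sets is a subspace, the corollary is a form of
Gordon's escape theorem. We remove the assumption of convexity from all of the sets.

\subsubsection*{Random Matrices and Spin Glasses}
That the extreme eigenvalues of sums and products of randomly rotated matrices
converge to the free edges follows from strong asymptotic freeness; see \cite{CM}
for the unitary case. Our bounds in Section~\ref{sec:transforms} have errors that
do not involve the norms of the matrices. More importantly, the additive bounds
apply to the maximum over any set. Maximizing over the discrete cube gives the ground
state energy of the orthogonally invariant spin glasses of Marinari, Parisi and
Ritort \cite{MPR}, whose free energy at high temperature was found by Fan and Wu \cite{FW}.

\subsubsection*{Lie Theory}
The action of $SO(N,2)$ that we use is the classical one from Lie sphere geometry
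\cite{Ce}. The sign in Lemma~\ref{lem:sign} is an instance of the positivity of the
Killing form on minimal invariant cones in Hermitian Lie algebras, studied by
Vinberg \cite{Vi}; we prove it directly. Exploiting the sign of mixed second
derivatives is the idea behind Slepian's lemma. The new step is to use the Casimir
operator in place of Gaussian interpolation.

\subsection{Transforms and Eigenvalue Bounds}\label{sec:transforms}

For a real symmetric $n\times n$ matrix $A$, let
$\cG_A(z)=\frac1n\tr(z-A)^{-1}$. For $w>0$, let $\cK_A(w)$ be the solution
$z>\lambda_{\max}(A)$ of $\cG_A(z)=w$, and let $\cR_A(w)=\cK_A(w)-1/w$. These are
the transforms that \cite{MSS} attach to the characteristic polynomial of $A$.
Their inequality for the $R$-transform shows that the expected characteristic
polynomial of $\sum_jU_j^TA_jU_j$ has no root above $\sum_j\cR_{A_j}(w)+1/w$.
Since $\delta(\S)=1$, the case $S=\S$ of the next theorem is the same bound for
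the random matrix.

In the three theorems below, $C$ and $c$ are positive absolute constants, all matrices
are real and $N\times N$, $w>0$, and $0<\eps<1$.

\begin{theorem}\label{thm:add}
Let $A_1,\dots,A_k$ be symmetric and let $S\subseteq\S$ be compact and nonempty.
With probability at least $1-Ck^2Ne^{-cN\eps^2}$,
\[
 \max_{v\in S}\Big\langle v,\sum_{j=1}^kU_j^TA_jU_j\,v\Big\rangle
 \le\sum_{j=1}^k\cR_{A_j}(w)+\frac{\delta(S)+k\eps}{w}.
\]
\end{theorem}

For example, the cube $S=\{\pm N^{-1/2}\}^N$ has $\delta(S)=2/\pi+O(1/N)$. So the
ground state energy of the Ising model with couplings $U^TAU$ is at most
$\cR_A(w)+(2/\pi+o(1))/w$, whatever the spectrum of $A$. For the semicircle law
this gives $2\sqrt{2/\pi}$, the bound that Slepian's lemma gives for the
Sherrington--Kirkpatrick model.

For positive definite $A$, let $z_A(w)$ be the solution $z>\lambda_{\max}(A)$ of
$z\cG_A(z)-1=w$. The $S$-transform inequality of \cite{MSS} bounds the largest
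root of the multiplicative convolution by $\frac{w}{w+1}z_A(w)z_B(w)$.

\begin{theorem}\label{thm:mult}
Let $A$ and $B$ be positive definite. With probability at least $1-CNe^{-cN\eps^2}$,
\[
 \lambda_{\max}\big(A^{1/2}U^TBUA^{1/2}\big)\le\frac{w+\eps}{w+1}\,z_A(w)\,z_B(w).
\]
\end{theorem}

For any square matrix $A$, let
$\widehat A=\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$.
The case $S=T=\S$ of our last theorem corresponds to the bound of \cite{MSS} for
the asymmetric additive convolution.

\begin{theorem}\label{thm:asym}
Let $A_1,\dots,A_k$ be square matrices and let $S,T\subseteq\S$ be compact and
nonempty. With probability at least $1-Ck^2Ne^{-cN\eps^2}$,
\[
 \max_{y\in S,\,v\in T}\Big\langle y,\sum_{j=1}^kU_j^TA_jV_j\,v\Big\rangle
 \le\sum_{j=1}^k\cR_{\widehat A_j}(w)+\frac{(\delta(S)+\delta(T))/2+k\eps}{w}.
\]
\end{theorem}

\begin{remark}
Like their Gaussian models, these results are one-sided, and for a particular
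nonconvex set they need not be attained. They concern the orthogonal group only.
We prove nothing about unitary or permutation matrices, although these have the same
expected characteristic polynomials (with signs, in the case of permutations).
\end{remark}

\subsection{Notation and Organization}

We write $\sigma$ for the uniform probability measure on $\S$, and
$\kappa_\lambda=\E\,e^{-\lambda d(g,h)}$. Since $\E\,d(g,h)=\pi/2$, Jensen's
inequality gives $\kappa_\lambda\ge e^{-\lambda\pi/2}$. The values of $C$ and $c$
may change from line to line.

We use the following consequence of the logarithmic Sobolev inequality on the
sphere \cite[Sections 5.2, 5.4 and 5.7]{BGL}. If $F$ is a function of several
independent uniform points of $\S$ that is $L$-Lipschitz for the product
Riemannian metric, then for $\lambda\in\R$ and $r>0$,
\begin{equation}\label{eq:conc}
 \E\,e^{\lambda(F-\E F)}\le e^{\lambda^2L^2/(2(N-1))}
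 \quad\text{and}\quad
 \P(F\ge\E F+r)\le e^{-(N-1)r^2/(2L^2)} .
\end{equation}
The only other outside facts we need are the weak and strong maximum principles
for elliptic operators and the solvability of the Dirichlet problem on a ball
\cite[Chapters 3 and 6]{GT}.

Section~\ref{sec:comparison} proves Theorems~\ref{thm:sums} and~\ref{thm:pairs}.
Section~\ref{sec:intersections} treats intersections, and Section~\ref{sec:bounds}
derives the transform bounds.

\section{Comparison by a Maximum Principle}\label{sec:comparison}

We regard a point $v\in\S$ carrying a weight $t$ as a point of the cylinder
$\cE=\S\times\R$, and we think of $t$ as time. The \emph{past} of $a=(v,t)$ is the
open set
\[
 \past(a)=\{(x,s)\in\cE: s<t-d(x,v)\}.
\]
Fix $\lambda>0$ and let $\mu$ be the measure $\lambda e^{\lambda s}\,d\sigma(x)\,ds$
on $\cE$. Then
\begin{equation}\label{eq:cone}
 \mu(\past(v,t))=e^{\lambda t}\kappa_\lambda .
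\end{equation}
Fix also $1$-Lipschitz functions $f_1,\dots,f_m$ on $\S$ that satisfy
\begin{equation}\label{eq:H}
 f_i(x)\le f_l(-x)+\pi\qquad\text{for all }i,l\text{ and all }x\in\S .
\end{equation}
This holds if the $f_i$ are all equal, and it holds if $f_i=-d(\cdot,x_i)$ for all $i$.
For $J\subseteq[m]$, let
\[
 Y(J)=\E\max_{i\in J}e^{\lambda f_i(h)},\qquad Y(\varnothing)=0 .
\]
Note that $Y$ is nondecreasing in $J$. A \emph{configuration} is a family
$\alpha=(a_i)_{i\in J}$ of points $a_i=(v_i,t_i)\in\cE$, indexed by a nonempty
set $J\subseteq[m]$. We attach two numbers to it:
\begin{align*}
 \Phi(\alpha)&=\E\max_{i\in J}e^{\lambda(t_i+f_i(Uv_i))},\\
 Z(\alpha)&=\int_{\cE}\psi_\alpha\,d\mu,
 \qquad\text{where}\quad\psi_\alpha(y)=Y\big(\{i\in J:y\in\past(a_i)\}\big).
\end{align*}
Both are positive, and both are continuous on $\cE^J$ by dominated convergence.
Theorems~\ref{thm:sums} and~\ref{thm:pairs} are consequences of the following statement.

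\begin{proposition}\label{prop:main}
Every configuration $\alpha$ satisfies $\kappa_\lambda\Phi(\alpha)\le Z(\alpha)$.
\end{proposition}

We will move $\alpha$ by the conformal group of $\cE$. Along an orbit, $\Phi$ is
a subsolution and $Z$ is a solution of one elliptic equation. So the ratio
$\Phi/Z$ is largest in the limit where the configuration collapses, and there it
is easy to compute.

\subsection{The Conformal Group}

The group $SO_0(N,2)$ acts on the rays of the cone
$\{(x,y)\in\R^N\times\R^2:|x|=|y|\}$. Each ray contains one point of the form
$(v,\cos t,\sin t)$ with $v\in\S$, so $\cE$ is a covering space of the set of rays.
Let $G$ be the universal cover of $SO_0(N,2)$. The action lifts to an action of
$G$ on $\cE$.

The form $|x|^2-|y|^2$ induces on $\cE$ the conformal class of the Lorentzian
metric $dv^2-dt^2$. Hence $G$ preserves this class, and since $G$ is connected it
preserves the direction of time. The set $\past(a)$ consists of the points that
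can be joined to $a$ by a future-directed timelike curve. Therefore
\begin{equation}\label{eq:causal}
 \past(\gamma a)=\gamma\past(a)\qquad\text{for all }\gamma\in G .
\end{equation}

The Lie algebra of $G$ has a basis consisting of the rotations $R_{bc}$, for
$1\le b<c\le N$, the time translation $T$, and the boosts $P_b$ and $Q_b$, for
$1\le b\le N$, which mix the $b$th coordinate of $x$ with the first and the second
coordinate of $y$. Let $F$ be a smooth function on $\cE$, and let $p\perp v$ be its
gradient along $\S$. Differentiating the action gives
\begin{equation}\label{eq:fields}
 R_{bc}F=v_bp_c-v_cp_b,\qquad TF=\partial_tF,\qquad
 P_bF+\mathrm{i}\,Q_bF=e^{\mathrm{i}t}\,(p_b+\mathrm{i}\,v_b\,\partial_tF).
\end{equation}
The Casimir operator is
\[
 \Cas=\sum_b(P_b^2+Q_b^2)-\sum_{b<c}R_{bc}^2-T^2 .
\]
We let $G$ act diagonally on $\cE^J$, and we let an element $X$ of the Lie algebra
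act on functions on $G$ by $XF(\gamma)=\frac{d}{dr}F(\exp(rX)\gamma)|_{r=0}$. With these
conventions, pulling back by an orbit map $\gamma\mapsto\gamma\alpha$ commutes with
every $X$, and so with $\Cas$.

For a function $F$ with a given point $a$ and a function $F'$ with a given point $a'$, define
\[
 \Omega(F,a;F',a')=\sum_X\pm\,XF(a)\,XF'(a'),
\]
where $X$ runs over the basis and the signs are those in $\Cas$. Suppose that
$a=(v,t)$ and $a'=(v',t')$, that the gradients along $\S$ are $p$ and $p'$, and that
the time derivatives are $q$ and $q'$. Then \eqref{eq:fields} gives
\begin{equation}\label{eq:Omega}
\begin{split}
 \Omega={}&\cos(t-t')\big(\ip{p}{p'}+qq'\ip{v}{v'}\big)
 -\sin(t-t')\big(q\ip{v}{p'}-q'\ip{p}{v'}\big)\\
 &-\big(\ip{v}{v'}\ip{p}{p'}-\ip{v}{p'}\ip{p}{v'}\big)-qq' .
\end{split}
\end{equation}

\begin{lemma}\label{lem:zero}
We have $\Omega=0$ whenever $a=a'$. Moreover, $\Cas F=0$ for every smooth function
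$F$ on $\cE$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:Omega}, as $p$ and $p'$ are then orthogonal to $v=v'$.
It says that the second order part of $\Cas$ vanishes on $\cE$. Since $\Cas1=0$,
the operator $\Cas$ is a vector field on $\cE$. By \eqref{eq:fields} it commutes
with $O(N)$, with translations in $t$, and with $t\mapsto-t$. The stabilizer of
$v$ in $O(N)$ contains a map acting as $-1$ on $v^\perp$, so the component of this
vector field along $\S$ vanishes. Its time component is constant and changes
sign under $t\mapsto-t$, so it vanishes as well.
\end{proof}

The next lemma is the source of all the inequalities in this paper.

\begin{lemma}\label{lem:sign}
If $q=q'=1$, $|p|\le1$ and $|p'|\le1$, then $\Omega\le0$ for all $a$ and $a'$.
\end{lemma}

\begin{proof}
Let
\[
 M=\begin{pmatrix}\ip{v}{v'}&\ip{v}{p'}\\ \ip{p}{v'}&\ip{p}{p'}\end{pmatrix}
 =\begin{pmatrix}v&p\end{pmatrix}^T\begin{pmatrix}v'&p'\end{pmatrix}.
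\]
Each factor has orthogonal columns of length at most $1$, so $\|M\|\le1$. Write the
singular values of $M$ as $s_1$ and $|s_2|$, where $1\ge s_1\ge|s_2|$ and
$\det M=s_1s_2$. By \eqref{eq:Omega},
\[
 \Omega=\cos(t-t')\,(M_{11}+M_{22})-\sin(t-t')\,(M_{12}-M_{21})-\det M-1 .
\]
Now $(M_{11}+M_{22})^2+(M_{12}-M_{21})^2=\|M\|_F^2+2\det M=(s_1+s_2)^2$. By
Cauchy--Schwarz,
\[
 \Omega\le s_1+s_2-s_1s_2-1=-(1-s_1)(1-s_2)\le0 .\qedhere
\]
\end{proof}

\subsection{Subsolutions and Solutions}

Consider the operator
\[
 \cL=\sum_b(P_b^2+Q_b^2)+\sum_{b<c}R_{bc}^2+T^2-2\lambda^2
\]
on $G$. It is elliptic, because the vector fields in it span every tangent space,
and its zeroth order coefficient is negative. If a function $F$ on $G$ satisfies
\begin{equation}\label{eq:equiv}
 R_{bc}F=0\ \text{ for all }b<c\qquad\text{and}\qquad TF=\lambda F,
\end{equation}
then $\cL F=\Cas F$.

\begin{lemma}\label{lem:sub}
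Assume that the $f_i$ are smooth. For every configuration $\alpha$, the function
$\gamma\mapsto\Phi(\gamma\alpha)$ is a locally uniform limit of smooth functions
$F$ on $G$ with $\cL F\ge0$.
\end{lemma}

\begin{proof}
For $\beta\ge\lambda$, define
$\varphi(u)=\big(\sum_{i\in J}e^{\beta u_i}\big)^{\lambda/\beta}$ on $\R^J$. For $i\ne l$,
\[
 \partial_i\partial_l\varphi=\lambda(\lambda-\beta)
 \Big(\sum_je^{\beta u_j}\Big)^{\lambda/\beta-2}e^{\beta(u_i+u_l)}\le0 .
\]
Fix $U$, and put $H_i(v,t)=t+f_i(Uv)$. The time derivative of $H_i$ is $1$, and its
gradient along $\S$ has length at most $1$. Let
$F_U(\alpha)=\varphi\big((H_i(a_i))_{i\in J}\big)$. The chain rule gives
\[
 \Cas F_U=\sum_i\partial_i\varphi\cdot(\Cas H_i)(a_i)
 +\sum_{i,l}\partial_i\partial_l\varphi\cdot\Omega(H_i,a_i;H_l,a_l).
\]
By Lemma~\ref{lem:zero}, the first sum and the terms with $i=l$ vanish. By
Lemma~\ref{lem:sign}, each remaining term is a product of two nonpositive numbers.
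So $\Cas F_U\ge0$.

Let $\Phi_\beta=\E F_U$. This is smooth and satisfies $\Cas\Phi_\beta\ge0$. It is
invariant under rotations because $U$ is Haar distributed, and it is multiplied by
$e^{\lambda r}$ when all times are increased by $r$. So
$\gamma\mapsto\Phi_\beta(\gamma\alpha)$ satisfies \eqref{eq:equiv}, and $\cL$ of it
is nonnegative. Finally, $\Phi\le\Phi_\beta\le m^{\lambda/\beta}\Phi$, and we let
$\beta\to\infty$.
\end{proof}

\begin{lemma}\label{lem:sol}
For every configuration $\alpha$, the function $\gamma\mapsto Z(\gamma\alpha)$ is a
locally uniform limit of smooth functions $F$ on $G$ with $\cL F=0$.
\end{lemma}

\begin{proof}
For a smooth compactly supported function $\chi$ on $\cE$, let
\[
 F_\chi(\gamma)=\int\chi(\gamma^{-1}y)\,d\mu(y).
\]
Then $F_\chi(\exp(rX)\gamma)=\int(\chi\circ\gamma^{-1})(\exp(-rX)y)\,d\mu(y)$.
Differentiating twice in $r$ and summing over $X$ gives
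$\Cas F_\chi(\gamma)=\int\Cas(\chi\circ\gamma^{-1})\,d\mu$, which is $0$ by
Lemma~\ref{lem:zero}. The form of $\mu$ shows that $F_\chi$ satisfies
\eqref{eq:equiv}. So $\cL F_\chi=0$.

By \eqref{eq:causal}, $\psi_{\gamma\alpha}=\psi_\alpha\circ\gamma^{-1}$. Since $Y$ is
nondecreasing, $\psi_\alpha$ is a finite nonnegative combination of indicators of
open sets. It is therefore the increasing limit of nonnegative smooth compactly
supported functions $\chi_n$. Then $F_{\chi_n}(\gamma)$ increases to
$Z(\gamma\alpha)$. The limit is continuous, so the convergence is locally uniform by
Dini's theorem.
\end{proof}

\begin{lemma}\label{lem:max}
Let $u\le0$ be a locally uniform limit of smooth functions $u_n$ on $G$ with
$\cL u_n\ge0$. If $u$ vanishes at one point, then it vanishes identically.
\end{lemma}

\begin{proof}
Suppose that $u(\gamma_0)=0$, and let $B$ be any small coordinate ball centered at
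$\gamma_0$. Let $H$ solve $\cL H=0$ in $B$ with $H=u$ on $\partial B$. The weak
maximum principle gives $H\le0$ and $u_n-H\le\max_{\partial B}|u_n-u|$ in $B$. So
$u\le H\le0$ in $B$, and $H(\gamma_0)=0$. By the strong maximum principle, $H=0$.
Hence $u=0$ on $\partial B$. As the radius of $B$ was arbitrary, the zero set of $u$
is open. It is also closed, and $G$ is connected.
\end{proof}

\subsection{Collapsed Configurations}

Call a configuration \emph{collapsed} if there are $e\in\S$ and integers $n_i$ such
that $a_i=((-1)^{n_i}e,\,n_i\pi)$ for all $i\in J$.

\begin{lemma}\label{lem:orbit}
The closure of every orbit $G\alpha$ contains a collapsed configuration.
\end{lemma}

\begin{proof}
Choose $e\in\S$ with $\ip{e}{v_i}+\cos t_i\ne0$ for all $i\in J$. This excludes only
a set of measure zero. Consider the boosts generated by $\sum_be_bP_b$. They send the
pair of coordinates $(\xi,\zeta)=(\ip{e}{x},y_1)$ to
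\[
 (\xi\cosh r+\zeta\sinh r,\ \xi\sinh r+\zeta\cosh r)
\]
and fix the orthogonal coordinates. As $r\to\infty$, the ray through
$(v_i,\cos t_i,\sin t_i)$ therefore converges to the ray through $(e,1,0)$ or the ray
through $(-e,-1,0)$. A lift of a convergent path to a covering space is convergent.
So each $a_i$ converges in $\cE$ to a point of the form $((-1)^ne,n\pi)$.
\end{proof}

\begin{lemma}\label{lem:collapsed}
If $\alpha$ is collapsed, then $\kappa_\lambda\Phi(\alpha)\le Z(\alpha)$.
\end{lemma}

\begin{proof}
Let $n=\max_in_i$, let $J'=\{i:n_i=n\}$, and fix $l\in J'$. The point
$x=(-1)^nUe$ is uniform on $\S$. We claim that for $i\notin J'$,
\[
 n_i\pi+f_i\big((-1)^{n-n_i}x\big)\le n\pi+f_l(x).
\]
If $n-n_i$ is odd, this follows from \eqref{eq:H}. If $n-n_i$ is even, it is at
least $2$, and we use $f_i(x)\le f_l(-x)+\pi\le f_l(x)+2\pi$. So only indices in $J'$
matter for the maximum defining $\Phi$, and $\Phi(\alpha)=e^{\lambda n\pi}Y(J')$.

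All the points $a_i$ with $i\in J'$ equal $a_l$, so $\psi_\alpha\ge Y(J')$ on
$\past(a_l)$. By \eqref{eq:cone}, $Z(\alpha)\ge Y(J')e^{\lambda n\pi}\kappa_\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Replace each $f_i$ by $x\mapsto\int f_i(Wx)\,\nu(dW)$, where $\nu$ is a probability
measure on $SO(N)$ with a smooth density supported near the identity. This makes the
$f_i$ smooth, preserves the Lipschitz condition and \eqref{eq:H}, and changes them by
a uniformly small amount. So we may assume that they are smooth.

Let $\rho$ be the supremum of $\Phi/Z$ over all configurations, with all index sets
$J$. We first show that it is attained. The ratio is unchanged when a constant is
added to all of the times, so we may assume that $\max_it_i=0$. By \eqref{eq:H},
$f_i(x)\le f_l(x')+2\pi$ for all $i,l,x,x'$. So deleting the points with $t_i<-2\pi$
does not change $\Phi$, and it does not increase $Z$. We may thus restrict to
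configurations with all times in $[-2\pi,0]$. These form a finite union of compact
sets, on which $\Phi/Z$ is continuous.

Let $\alpha$ attain the supremum, and define
\[
 u(\gamma)=\Phi(\gamma\alpha)-\rho\,Z(\gamma\alpha).
\]
Then $u\le0$, and $u$ vanishes at the identity. Lemmas~\ref{lem:sub},
\ref{lem:sol} and~\ref{lem:max} show that $u=0$ on $G$. So $\Phi/Z=\rho$ on the orbit
of $\alpha$, and by continuity on its closure. By Lemmas~\ref{lem:orbit}
and~\ref{lem:collapsed}, $\rho\le1/\kappa_\lambda$.
\end{proof}

\subsection{The Two Comparison Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Choose $v_1,\dots,v_m\in\S$ and put $t_i=f_1(v_i)$. Apply
Proposition~\ref{prop:main} with all $m$ of the functions equal to $f_2$. Then
$Y(J)=\E\,e^{\lambda f_2(h)}$ for every nonempty $J$. Since $f_1$ is $1$-Lipschitz,
every $\past(a_i)$ lies in $\{(x,s):s<f_1(x)\}$, which has $\mu$-measure
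$\E\,e^{\lambda f_1(g)}$. Therefore
\[
 \kappa_\lambda\,\E\max_ie^{\lambda(f_1(v_i)+f_2(Uv_i))}
 \le\E\,e^{\lambda f_1(g)}\cdot\E\,e^{\lambda f_2(h)} .
\]
Letting the $v_i$ run through a dense sequence proves \eqref{eq:sums}. If
$f_1=-d(\cdot,p)$, then the maximum in \eqref{eq:sums} is $f_2(Up)$, and equality
holds. The case of $f_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
By monotone convergence we may assume that $\cP$ consists of finitely many pairs
$(v_i,x_i)$, with weights $t_i$. Apply Proposition~\ref{prop:main} with
$f_i=-d(\cdot,x_i)$. It remains to bound
\[
 Z(\alpha)=\E\int_{\R}\lambda\,\Theta(s)\,ds,\qquad
 \Theta(s)=\max\big\{e^{\lambda(s-d(h,x_i))}:\ s<t_i-d(g,v_i)\big\},
\]
where the maximum of the empty set is $0$. Put
\[
 s^*=\max_i\big(t_i-d(g,v_i)\big)\quad\text{and}\quad
 M=\max_i\big(t_i-d(g,v_i)-d(h,x_i)\big).
\]
Then $M\ge s^*-\pi$. We have $\Theta(s)=0$ for $s\ge s^*$, and
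$\Theta(s)\le\min(e^{\lambda M},e^{\lambda s})$ for all $s$. Splitting the integral
at $s^*-\pi$ gives
\[
 \int\lambda\,\Theta(s)\,ds\le e^{\lambda(s^*-\pi)}+\pi\lambda\,e^{\lambda M}
 \le(1+\pi\lambda)\,e^{\lambda M}.\qedhere
\]
\end{proof}

\section{Intersections of Rotated Sets}\label{sec:intersections}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
First let $k=1$, and assume that $\cP$ is nonempty. The function
\[
 D=\min_{(v,x)\in\cP}\big(d(g,v)+d(h,x)\big)
\]
of $(g,h)$ is $\sqrt2$-Lipschitz. We consider two cases.

Suppose that $\E D\ge\pi/2+\eps/2$. Apply Theorem~\ref{thm:pairs} with $t=0$, and
use $\kappa_\lambda\ge e^{-\lambda\pi/2}$ and \eqref{eq:conc}. This gives
\[
 \P\big(Uv=x\text{ for some }(v,x)\in\cP\big)
 \le(1+\pi\lambda)\,e^{\lambda\pi/2}\,\E\,e^{-\lambda D}
 \le(1+\pi\lambda)\exp\Big(-\frac{\lambda\eps}{2}+\frac{\lambda^2}{N-1}\Big).
\]
For $\lambda=(N-1)\eps/4$ we have $1+\pi\lambda\le N$, and the right side is at most
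$\eta(\eps)$.

Suppose instead that $\E D<\pi/2+\eps/2$. By \eqref{eq:conc}, $D\le\pi/2+\eps$ with
probability at least $1-\eta(\eps)$. The function $r\mapsto(\cos r)_+^2$ is
$1$-Lipschitz on $[0,\pi]$, and $\cos^2r+\cos^2r'\ge1$ when $r,r'\ge0$ and
$r+r'\le\pi/2$. So when $D\le\pi/2+\eps$, some pair in $\cP$ has
$\ip{g}{v}_+^2+\ip{h}{x}_+^2\ge1-\eps$. The right side of the inequality in the
theorem is then at least $1$.

For general $k$, replace the constraints one at a time. At step $j$, condition on
$g_i,h_i$ for $i<j$ and on $U_i$ for $i>j$. The tuples in $\cP$ that satisfy the
current constraints for all $i\ne j$ form a compact set. Apply the case $k=1$ to its
projection onto the coordinates $(v_j,x_j)$.
\end{proof}

In our applications the same vector is fed to all of the rotations. The vectors $g_j$
can then be eliminated.

\begin{lemma}\label{lem:common}
For every compact $\cQ\subseteq\S^k$ and $0<\eps<1$,
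\begin{multline*}
 \P\big((U_1v,\dots,U_kv)\in\cQ\text{ for some }v\in\S\big)\\
 \le\P\Big(\max_{x\in\cQ}\sum_{j=1}^k\ip{h_j}{x_j}_+^2\ge k-1-2k\eps\Big)
 +2k^2\eta(\eps).
\end{multline*}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:escape} to the tuples $(v,x_1,\dots,v,x_k)$ with $v\in\S$ and
$x\in\cQ$, and add up the $k$ resulting inequalities. By \eqref{eq:conc}, with
probability at least $1-k^2\eta(\eps)$ we have $|\ip{g_i}{g_j}|\le\eps$ for all
$i\ne j$. The Gram matrix of the $g_j$ then has norm at most $1+k\eps$, so
$\sum_j\ip{g_j}{v}^2\le1+k\eps$ for every $v\in\S$.
\end{proof}

For a nonempty compact set $S$, the function $h\mapsto\max_{x\in S}\ip{h}{x}_+^2$ is
$2$-Lipschitz. So \eqref{eq:conc} gives
\begin{equation}\label{eq:delta}
 \P\Big(\max_{x\in S}\ip{h}{x}_+^2>\delta(S)+\eps\Big)\le\eta(\eps).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:kinematic}]
Apply Lemma~\ref{lem:common} to $\cQ=S_1\times\dots\times S_k$, and recall that
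$U_j^{-1}$ has the same law as $U_j$. By \eqref{eq:delta}, with probability at least
$1-k\eta(\eps)$ the maximum in that lemma is at most $\sum_j\delta(S_j)+k\eps$. By
hypothesis this is less than $k-1-2k\eps$.
\end{proof}

\section{Transform bounds}\label{sec:bounds}

The Cauchy transform enters through one lemma. Informally, it says that if
$\tr X^{-1}\le N$, then the set where $\ip{x}{Xx}\le s$ has dimension at most $sN$.
From this point of view, the $R$-transform inequality is the statement that
codimensions add.

\begin{lemma}\label{lem:quad}
Let $r\in\{1,2\}$, and let $X$ be a positive definite matrix on $(\R^N)^r$ such that
each of the $r$ diagonal blocks of $X^{-1}$ has trace at most $N$. For $0<\eps<1$,
with probability at least $1-CNe^{-cN\eps^2}$,
\[
 \sum_{l=1}^r\ip{h_l}{y_l}^2\le\ip{y}{Xy}+\eps|y|^2
 \qquad\text{for all }y=(y_1,\dots,y_r).
\]
\end{lemma}

\begin{proof}
We may assume that $\eps\ge N^{-1/2}$, as the claim is otherwise trivial for
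suitable $C$. Define $H:\R^r\to(\R^N)^r$ by $Hb=(b_1h_1,\dots,b_rh_r)$. This is an
isometry, and the left side above is $|H^Ty|^2$. For a unit vector $b\in\R^r$ and
$s>0$, let
\[
 F_{b,s}=\max\big\{\ip{Hb}{y}^2:\ |y|\le1,\ \ip{y}{Xy}\le s\big\}.
\]
By Cauchy--Schwarz, $F_{b,s}\le s\ip{Hb}{X^{-1}Hb}$. The $h_l$ are independent with
mean zero and covariance $I/N$, so $\E F_{b,s}\le s$. Also, $F_{b,s}$ is a
$2$-Lipschitz function of $(h_1,\dots,h_r)$.

Let $\eps'=\eps/3$. Let $b$ range over an $\eps'$-net of the unit sphere of $\R^r$
with at most $C/\eps$ points, and let $s$ range over the multiples of $\eps'$ in
$(0,2]$. There are at most $CN$ pairs $(b,s)$. By \eqref{eq:conc}, with the stated
probability $F_{b,s}\le s+\eps'$ for all of them.

Now let $|y|=1$. If $\ip{y}{Xy}\ge1$, there is nothing to prove. Otherwise, choose $s$
with $s-\eps'\le\ip{y}{Xy}\le s$, and choose $b$ in the net with
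$\ip{b}{H^Ty}^2\ge|H^Ty|^2-\eps'$. Then
\[
 |H^Ty|^2\le F_{b,s}+\eps'\le\ip{y}{Xy}+3\eps' .\qedhere
\]
\end{proof}

\subsection{Sums of symmetric matrices}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Let $U_0$ be one more Haar matrix. The matrices $U_jU_0^T$ are independent and Haar
distributed. So the law of the maximum does not change if we take it over the vectors
$v$ with $U_0v\in S$. Put
\[
 z=\sum_{j=1}^k\cR_{A_j}(w)+\frac{\delta(S)+7k\eps}{w},\qquad
 \cQ=\Big\{x\in S\times\S^k:\ \sum_{j=1}^k\ip{x_j}{A_jx_j}\ge z\Big\},
\]
where $x=(x_0,\dots,x_k)$. We must bound the probability that
$(U_0v,\dots,U_kv)\in\cQ$ for some $v$.

The matrix $X_j=w(\cK_{A_j}(w)-A_j)$ is positive definite, and $\tr X_j^{-1}=N$. For a
unit vector $x_j$,
\[
 \ip{x_j}{X_jx_j}=1+w\,\cR_{A_j}(w)-w\ip{x_j}{A_jx_j}.
\]
By Lemma~\ref{lem:quad} and \eqref{eq:delta}, with probability at least
$1-CkNe^{-cN\eps^2}$ every $x\in\cQ$ satisfies
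\[
 \sum_{j=0}^k\ip{h_j}{x_j}_+^2
 \le\delta(S)+k+w\sum_{j=1}^k\cR_{A_j}(w)-wz+(k+1)\eps
 =k-(6k-1)\eps .
\]
This is less than $k-2(k+1)\eps$. So Lemma~\ref{lem:common}, applied with $k+1$
rotations, bounds the probability in question by $Ck^2Ne^{-cN\eps^2}$. Replacing
$\eps$ by $\eps/7$ finishes the proof.
\end{proof}

\subsection{Products of positive matrices}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Write $z_A=z_A(w)$ and $z_B=z_B(w)$, and define
\[
 X_1=w\,(z_AA^{-1}-I)\quad\text{and}\quad X_2=(1+w)\,(I-B/z_B).
\]
These matrices are positive definite, and the definitions of $z_A$ and $z_B$ say that
$\tr X_1^{-1}=\tr X_2^{-1}=N$. Equivalently, $\cK_{-X_j}(1)=0$, so
$\cR_{-X_j}(1)=-1$. Apply Theorem~\ref{thm:add} to $-X_1$ and $-X_2$, with $S=\S$ and
with the parameters $1$ and $\eps/2$. After conjugating by the first rotation, we find
that with the stated probability
\[
 X_1+U^TX_2U\succeq(1-\eps)I .
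\]
Since $I\preceq z_AA^{-1}$, this gives
\[
 \frac{1+w}{z_B}\,U^TBU\preceq w\,z_AA^{-1}+\eps I\preceq(w+\eps)\,z_AA^{-1}.
\]
Now multiply by $A^{1/2}$ on both sides.
\end{proof}

\subsection{Sums of asymmetric matrices}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
As before, we introduce $U_0$ and $V_0$ and maximize over $y$ and $v$ with $U_0y\in S$
and $V_0v\in T$. Put
\[
 z=\sum_{j=1}^k\cR_{\widehat A_j}(w)+\frac{(\delta(S)+\delta(T))/2+7k\eps}{w}.
\]
Let $\cQ$ be the set of tuples $(y_0,\dots,y_k,v_0,\dots,v_k)$ of unit vectors with
$y_0\in S$, $v_0\in T$ and $\sum_{j\ge1}\ip{y_j}{A_jv_j}\ge z$. Apply
Lemma~\ref{lem:common} to the $U_j$, conditionally on the $V_j$, which introduces
vectors $h_j$. Then apply it to the $V_j$, conditionally on the $h_j$, which introduces
vectors $h_j'$. Up to an error of $4(k+1)^2\eta(\eps)$, the probability that the
maximum is at least $z$ is at most the probability that some tuple in $\cQ$ has
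\begin{equation}\label{eq:asym}
 \sum_{j=0}^k\big(\ip{h_j}{y_j}_+^2+\ip{h_j'}{v_j}_+^2\big)\ge2k-4(k+1)\eps .
\end{equation}

Let $K_j=\cK_{\widehat A_j}(w)$ and $X_j=w(K_j-\widehat A_j)$. The diagonal blocks of
$X_j^{-1}$ are
\[
 w^{-1}K_j(K_j^2-A_jA_j^T)^{-1}\quad\text{and}\quad w^{-1}K_j(K_j^2-A_j^TA_j)^{-1}.
\]
They have equal traces, and these add up to $2N$. So Lemma~\ref{lem:quad} applies with
$r=2$. Outside an event of probability $CNe^{-cN\eps^2}$, it gives
\[
 \ip{h_j}{y_j}^2+\ip{h_j'}{v_j}^2
 \le2\big(1+w\,\cR_{\widehat A_j}(w)-w\ip{y_j}{A_jv_j}\big)+2\eps
\]
for all unit vectors $y_j$ and $v_j$. We use this for $j\ge1$, and \eqref{eq:delta} for
$j=0$. For every tuple in $\cQ$, the left side of \eqref{eq:asym} is then at most
$2k-(12k-2)\eps$, which is less than the right side. Replacing $\eps$ by $\eps/7$
completes the proof.
\end{proof}

\end{document}
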